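\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\ensuremath{(\mathrm{i})}}
\newcommand{\two}{\ensuremath{(\mathrm{ii})}}
\newcommand{\three}{\ensuremath{(\mathrm{iii})}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
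\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\RG}{\mathbf{R}\Gamma}

\title{Minimal models of threefold quotient singularities as moduli of $G$-constellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

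\begin{abstract}
Let $G$ be any finite subgroup of $\GL(3,\CC)$. We prove that every smooth relative minimal model of $\CC^3/G$ is the fine moduli space of $\theta$-stable $G$-constellations for some generic $\theta$, and that every relative minimal model, smooth or not, is the birational component of a moduli space of semistable $G$-constellations. This settles Jung's extension of the Craw--Ishii conjecture from $\SL(3,\CC)$ to $\GL(3,\CC)$. Both the tautological bundle and the stability parameter are constructed directly from a slope function on the minimal model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Minimal models and moduli spaces}
Let $G\subset\GL(V)$ be a finite subgroup, where $V=\CC^3$, and write $S=\CC[V]$, $R=S^G$ and $X=V/G=\Spec R$. There are two natural ways to improve the singularities of $X$.

The first is to pass to a \emph{relative minimal model}, that is, a projective birational morphism $f\colon Y\to X$ such that $Y$ has $\QQ$-factorial terminal singularities and $K_Y$ is $f$-nef. For $G\subset\SL(3,\CC)$, these are the projective crepant resolutions.

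The second is to form a moduli space. A \emph{$G$-constellation} is a $G$-equivariant $S$-module that is isomorphic to $\CC[G]$ as a representation. Let $\Theta$ be the space of additive $\QQ$-valued functions on representations of $G$ that vanish on $\CC[G]$. For $\theta\in\Theta$, a $G$-constellation is \emph{$\theta$-semistable} (resp.\ \emph{$\theta$-stable}) if $\theta$ is non-negative (resp.\ positive) on each nonzero proper equivariant submodule, and $\theta$ is \emph{generic} if the two notions agree. Geometric invariant theory provides a coarse moduli scheme $\cM_\theta$ of $\theta$-semistable $G$-constellations with an ample class $L(\theta)\in\Pic(\cM_\theta)_\QQ$, and $\cM_\theta$ is a fine moduli space when $\theta$ is generic \cite{King,CI}. The free orbits form an irreducible open subset whose reduced closure $Y_\theta$ is the \emph{birational component}.

For $G\subset\SL(3,\CC)$ and generic $\theta$, the scheme $\cM_\theta$ is a crepant resolution \cite{BKR,CI}. The Craw--Ishii conjecture asserts that every projective crepant resolution arises in this way. It was proved by Craw--Ishii~\cite{CI} for abelian groups and by Yamagishi~\cite{Yamagishi} in general. Jung proposed the following extension.

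\begin{conjecture}[{Jung \cite[Conjecture~1.1]{Jung}}]
\label{conj:Jung}
Let $G\subset\GL(3,\CC)$ be a finite subgroup such that $X$ has a smooth relative minimal model. Then each relative minimal model of $X$ is isomorphic to an irreducible component of $\cM_\theta$ for some $\theta$.
\end{conjecture}

Jung proved this for two families of cyclic groups of type $\frac1r(1,a,b)$ using toric methods. The proofs for $\SL(3,\CC)$ start from the $G$-Hilbert scheme and cross walls in $\Theta$, relying at each step on the fact that $\cM_\theta$ is smooth and derived equivalent to $[V/G]$. This is not available for $\GL(3,\CC)$, where even the $G$-Hilbert scheme can be reducible~\cite{CMT}.

\subsection{The main result}
We prove Conjecture~\ref{conj:Jung} in a stronger form. No smoothness hypothesis is needed, and when $Y$ is smooth it is the entire fine moduli space. The group may be non-abelian and may contain reflections.

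\begin{theorem}
\label{thm:main}
Let $G\subset\GL(3,\CC)$ be a finite subgroup, let $f\colon Y\to X$ be a relative minimal model and let $H$ be an ample line bundle on $Y$. Then:
\begin{enumerate}
\item[\one] there exist $\theta\in\Theta$ and a morphism $g\colon\cM_\theta\to Y$ over $X$ such that $L(\theta)=g^*H$ and $g$ restricts to an isomorphism $Y_\theta\cong Y$; and
\item[\two] there is a generic $\theta'$ arbitrarily close to $\theta$ such that the composition $\cM_{\theta'}\to\cM_\theta\to Y$ is an isomorphism of schemes over the smooth locus of $Y$.
\end{enumerate}
In particular, if $Y$ is smooth then $Y\cong\cM_{\theta'}$.
\end{theorem}

\begin{corollary}
\label{cor:contractions}
Let $Y'\to X$ be a projective birational morphism from a normal variety that is dominated by a relative minimal model. Then $Y'$ is the normalisation of $Y_\theta$ for some $\theta\in\Theta$. This applies in particular to the relative canonical model of $X$.
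\end{corollary}

Smooth relative minimal models occur for many non-abelian groups outside $\SL(3,\CC)$.

\begin{example}
Let $G_0\subset\SL(3,\CC)$ be any finite subgroup, choose $r>3$ congruent to $3$ modulo $|G_0|$, and let $G$ be generated by $G_0$ and the scalar matrices $\mu_r$. The group $G_0$ acts on the total space of $\cO_{\PP^2}(-r)$. If $\gamma\in G_0$ fixes a point over $[v]\in\PP^2$, with $\gamma v=\lambda v$, then $\gamma$ has determinant $\lambda^{r-3}=1$ on the tangent space. The quotient therefore has a projective crepant resolution $Y$ by \cite[Theorem~1.2]{BKR}. The canonical bundle of the total space is $\cO(r-3)$, so $K_Y$ is nef over $X$. By Theorem~\ref{thm:main}, $Y$ is a fine moduli space of $G$-constellations.
\end{example}

\begin{remark}
For subgroups of $\GL(2,\CC)$, the resolutions that arise as moduli spaces were determined by Ishii~\cite{Ishii} for abelian groups and for groups without reflections, and by Nimura~\cite{Nimura} in general. Nimura also treats singular models, including the case $G\subset\SL(3,\CC)$ of Corollary~\ref{cor:contractions}. His proof embeds $\GL(2,\CC)$ in $\SL(3,\CC)$ and applies Yamagishi's theorem. We do not use that theorem, so our argument gives a new proof of it.
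\end{remark}

\subsection{The construction and a first example}
We build the tautological bundle before choosing $\theta$. For a sheaf $F$ on $Y$ with proper support, let $\nu(F)$ be the linear coefficient of the Hilbert polynomial of $F$, perturbed by a small irrational multiple $\varepsilon$ of its multiplicity. The proof then has three steps.

First, $\nu$ singles out a reflexive sheaf $\cS$ on $Y$ extending the $R$-module $S$. Its quotients with proper support have $\nu\geq0$, while enlarging it along compact divisors adds a sheaf with $\nu<0$. Because $K_Y$ is nef, $\cO_Y$ has the first property and $\omega_Y$ has the second, and this forces $\cS$ to be Cohen--Macaulay (Sections~\ref{sec:slope} and~\ref{sec:extension}). Next, we show that $\RHom(\cS,-)$ is fully faithful on the smooth locus of $Y$ (Section~\ref{sec:functor}). Its left adjoint is $\Psi(N)=(\cS\otimes^{\mathbf L}_SN)^G$. Finally, we take $\theta$ to be a rational approximation of $\nu\circ\Psi$, and prove that a $G$-constellation $N$ is $\theta$-semistable exactly when $\Psi(N)$ is the structure sheaf of a point (Section~\ref{sec:stability}). This defines the morphism $g$, and the tautological bundle is $\cS^\vee$ (Section~\ref{sec:moduli}).

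\begin{example}
Let $G$ be of type $\frac1r(1,1,1)$ with $r\geq3$. Then $Y$ is the total space of $\cO_{\PP^2}(-r)$, with zero section $E$. For $H=\cO(1)$ we have $\nu(\cO_E(m))=m+\frac32+\varepsilon$, which gives $\cS=\bigoplus_{m=-1}^{r-2}\cO(m)$. Let $\rho_m$ be the character with $(\cS\otimes\rho_m)^G=\cO(m)$, regarded as a module supported at the origin. The Koszul complex gives
\[
\Psi(\rho_{-1})=\cO_E(-1),\qquad\Psi(\rho_0)=\Omega^1_E[1],\qquad\Psi(\rho_1)=\cO_E(-2)[2],
\]
and $\Psi(\rho_m)=0$ for $m\geq2$. The values of $\nu\circ\Psi$ on $\rho_{-1},\dots,\rho_{r-2}$ are therefore
\[
\tfrac12+\varepsilon,\quad-2\varepsilon,\quad-\tfrac12+\varepsilon,\quad0,\quad\dots,\quad0.
\]
The nonzero submodules of a fibre of $\cS^\vee$ over $E$ have classes $\rho_{-1}+\dots+\rho_m$. All have non-negative weight, and those of weight zero contain the trivial representation $\rho_0$. A small perturbation in favour of $\rho_0$ makes every fibre stable. The same perturbation produces $\theta'$ in general.
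\end{example}

Several ingredients have precedents. Modifying a sheaf along a divisor according to slopes goes back to Langton~\cite{Langton}, and $\cS$ is a version for several divisors of the optimal extensions that Chen--Sun~\cite{ChenSun} construct on the blow-up of a smooth point. Over curves of singularities we use the full sheaves of Artin--Verdier~\cite{AV} and Esnault~\cite{Esnault}. Stability parameters are identified with $K$-theory classes of rank zero, with $L(\theta)$ computed as a determinant, as in \cite[Section~5.1]{CI} and \cite[Section~4.2]{Craw}. The proof of Proposition~\ref{prop:semistable} imitates the construction of torsion pairs from rigid two-term complexes in \cite{AIR}. Kawamata constructed derived embeddings for a maximal $\QQ$-factorial terminalisation of $X$ \cite{KawamataGL3}, and for relative minimal models when $G$ is abelian \cite[Theorem~9.2]{KawamataSurvey}. We need an embedding whose kernel is a flat family of $G$-constellations, so we construct one directly.

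\section{A slope function on a minimal model}
\label{sec:slope}
Fix a relative minimal model $f\colon Y\to X$. Since $\theta$ can be rescaled, we may assume that $H$ is very ample.

\subsection{An inequality for compact divisors}
We use the following standard facts, for which see \cite{KM}. The variety $X$ is $\QQ$-factorial and log terminal, and $S$ is a maximal Cohen--Macaulay $R$-module. The threefold $Y$ is Cohen--Macaulay with finitely many singular points. Both varieties have rational singularities, so $\mathbf Rf_*\cO_Y=\cO_X$ and $f_*\omega=\omega_X$, where $\omega:=\omega_Y$. Write
\[
K_Y=f^*K_X-B,
\]
with $B$ exceptional. The coefficients of $B$ are less than $1$ as $X$ is log terminal, and they are non-negative by the negativity lemma \cite[Lemma~3.39]{KM}. Let $X^\circ$ and $Y^\circ$ denote the smooth loci. As $B\geq0$, no exceptional divisor lies over $X^\circ$, so $f$ is an isomorphism over $X^\circ$ by purity of the exceptional locus. We regard $X^\circ$ as an open subset of $Y^\circ$.

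A divisor on $Y$ is \emph{compact} if $f$ contracts each of its components to a point. Let $j\colon U\to Y$ be the inclusion of the complement of all compact prime divisors.

\begin{lemma}
\label{lem:inequality}
There exists $c>0$ such that every effective compact Weil divisor $D$ satisfies
\[
D\cdot(D+K_Y)\cdot H\leq-c\,D\cdot H^2.
\]
\end{lemma}
\begin{proof}
Write $(D_1,D_2)=D_1\cdot D_2\cdot H$ whenever one of the two divisors is compact. A general $\Sigma\in|H|$ is a smooth surface on which $f$ is proper and birational onto its image. The compact prime divisors meet $\Sigma$ in contracted curves with no common components. Hence the pairing is negative definite on compact divisors, and there exists $c_0>0$ such that $(P,P)\leq-c_0(P\cdot H^2)^2$ for each compact $\QQ$-divisor $P$. The pairing is non-negative on effective divisors with no common component.

Write $B=B'+B''$, where $B'$ is supported on $D$ and $B''$ shares no component with $D$. Put $P=D-B'$. Choose $0<a\leq1$ such that all coefficients of $B$ are at most $1-a$. Then $P\geq aD$. As $K_Y$ is $f$-nef, we have $(K_Y,P)\geq0$, and therefore
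\[
(D,D+K_Y)=(D,P)-(D,B'')\leq(D,P)=(P,P)-(K_Y,P)-(B'',P)\leq(P,P).
\]
Since $D\cdot H^2$ is a non-negative integer, we may take $c=c_0a^2$.
\end{proof}

\subsection{Positive and negative sheaves}
Call an open subset $W\subseteq Y$ \emph{large} if its complement is finite. Let $\cC(W)$ be the category of coherent sheaves on $W$ whose support has finite image in $X$. For $F\in\cC(Y)$, write
\begin{equation}
\label{eqn:Hilbert}
\chi(F\otimes H^n)=\tfrac12r(F)n^2+\nu_0(F)n+\chi(F).
\end{equation}
Here $r(F)=[F]\cdot H^2$, where $[F]$ is the effective compact divisor underlying $F$. If $r(F)=0$, then $\nu_0(F)$ is the degree of the $1$-cycle underlying $F$. For general $\Sigma\in|H|$, we have
\begin{equation}
\label{eqn:section}
\nu_0(F)=\chi(F|_\Sigma)+\tfrac12r(F).
\end{equation}
The functions $r$ and $\nu_0$ are additive and vanish on sheaves of finite length, so they descend to $\cC(W)$ for every large $W$. Fix an irrational number $0<\varepsilon<c/2$ and define
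\[
\nu:=\nu_0+\varepsilon r.
\]
Note that $\nu(F)\geq0$ if $\dim F\leq1$, and that $\nu(F)=0$ if and only if $F$ has finite length. We extend these functions to complexes by additivity.

\begin{definition}
Let $W$ be large. A coherent sheaf on $W$ is \emph{positive} if each of its quotients in $\cC(W)$ has $\nu\geq0$. A quasicoherent sheaf on $W$ is \emph{negative} if each nonzero coherent subsheaf lies in $\cC(W)$ and has $\nu<0$.
\end{definition}

There are no nonzero maps from a positive sheaf to a negative one. Positive sheaves are closed under quotients and extensions, while negative sheaves are closed under subsheaves, extensions and arbitrary direct sums. Both properties survive restriction to a smaller large open set, because coherent subsheaves and quotients extend.

\begin{lemma}
\label{lem:posneg}
\begin{enumerate}
\item[\one] Each $F\in\cC(W)$ has a positive subsheaf with negative quotient.
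\item[\two] If $\cE$ is a positive sheaf on $Y^\circ$, then so is $\cE\otimes\omega$.
\item[\three] The sheaf $\cO_Y$ is positive, and $j_*j^*\omega/\omega$ is negative.
\end{enumerate}
\end{lemma}
\begin{proof}
For \one, divide by the largest positive subsheaf to assume that $F$ has no nonzero positive subsheaf. Suppose $F$ is not negative, and choose $0\neq F'\subseteq F$ with $\nu(F')\geq0$ and $r(F')$ minimal. Let $F''\subseteq F'$. If $r(F'')<r(F')$ then $\nu(F'')\leq0$, and otherwise $\dim F'/F''\leq1$. In both cases $\nu(F'/F'')\geq0$. Thus $F'$ is positive, a contradiction.

For \two, equation \eqref{eqn:section} and Riemann--Roch on a curve give
\[
\nu(F\otimes\omega)=\nu(F)+K_Y\cdot[F]\cdot H\geq\nu(F)\quad\text{for }F\in\cC(Y^\circ).
\]

For \three, let $D$ be an effective compact Weil divisor. Equation \eqref{eqn:section} and adjunction on $\Sigma$ give
\[
\nu_0(\cO_D)=-\tfrac12D\cdot(D+K_Y)\cdot H,\qquad
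\nu_0\big(\cO_Y(K_Y+D)/\omega\big)=\tfrac12D\cdot(D+K_Y)\cdot H.
\]
A quotient $F\in\cC(Y)$ of $\cO_Y$ surjects onto $\cO_D$ for $D=[F]$, with kernel of dimension at most one. Hence $\nu(F)\geq\nu(\cO_D)\geq0$ by Lemma~\ref{lem:inequality}. A nonzero coherent subsheaf of $j_*j^*\omega/\omega$ has the form $F=\omega'/\omega$, where the reflexive hull of $\omega'$ is $\cO_Y(K_Y+D)$ for some nonzero effective compact $D$. Then $F$ embeds in $\cO_Y(K_Y+D)/\omega$ with cokernel of dimension at most one, so $\nu(F)\leq(\varepsilon-c/2)D\cdot H^2<0$.
\end{proof}

Let $Z$ be a finite union of closed fibres of $f$ and let $\cE$ be reflexive. The local cohomology sheaves satisfy
\begin{equation}
\label{eqn:localcoh}
\cH^0_Z(\cE)=0\quad\text{and}\quad\cH^1_Z(\cE)\subseteq j_*j^*\cE/\cE,
\end{equation}
because a section of $\cE$ defined away from $Z$ has poles only along compact divisors. In particular, $\cH^1_Z(\omega)$ is negative.

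\section{The optimal extension}
\label{sec:extension}
We now extend the sheaf defined by $S$ on $X^\circ$ across the exceptional divisors. Let $\cL$ be the $\cO_Y$-submodule of the constant sheaf $\CC(V)$ generated by $S$. For a prime $\pp\subset R$, write $Y_\pp=Y\times_X\Spec R_\pp$, with closed fibre $Z_\pp$, and write $\cL_\pp$ for the restriction of $\cL$ to $Y_\pp$.

\subsection{Divisors lying over curves}
No modification of $\cL$ is needed along these divisors.

\begin{lemma}
\label{lem:surface}
Let $\pp$ have height two. Then $\cL_\pp$ is locally free, $\RG(\cL_\pp)=S_\pp$, and
\[
\Hom\big(\cL_\pp\otimes\omega^a,\cH^1_{Z_\pp}(\cL_\pp)\big)=0\quad\text{for }a=0,1.
\]
\end{lemma}
\begin{proof}
The scheme $Y_\pp$ is regular of dimension two, its fibres over $\Spec R_\pp$ have dimension at most one, and $H^1(\cO_{Y_\pp})=0$. As $\cL_\pp$ is globally generated, we get $H^1(\cL_\pp)=0$. The double dual $\cL_\pp^{\vee\vee}$ is locally free and $\cL_\pp^{\vee\vee}/\cL_\pp$ has finite length. Both sheaves have module of sections $S_\pp$, because $S_\pp$ is reflexive, so they coincide.

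Next, $H^0(\cH^1_{Z_\pp}(\cL_\pp))=H^1_{Z_\pp}(\cL_\pp)=H^1_\pp(S_\pp)=0$. It remains to see that $\cL_\pp\otimes\omega$ is globally generated. By \cite[Theorem~12.1]{Lipman}, a line bundle with non-negative degree on all exceptional curves of a resolution of a rational surface singularity is globally generated, and this applies to $\omega$.
\end{proof}

\subsection{Compact divisors}
Here the extension is determined by $\nu$.

\begin{proposition}
\label{prop:extension}
There is a coherent reflexive sheaf $\cS$ with $\cL\subseteq\cS\subset\CC(V)$ and $\cS/\cL\in\cC(Y)$, which agrees with $\cL$ on $X^\circ$, such that:
\begin{enumerate}
\item[\one] $\cS$ is positive and $j_*j^*\cS/\cS$ is negative; and
\item[\two] $\cS$ is preserved by $G$ and by multiplication by elements of $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
The sheaf $\cL$ is globally generated, so it is positive by Lemma~\ref{lem:posneg}\three. The quotient $\cL^{\vee\vee}/\cL$ has dimension at most one, and it lies in $\cC(Y)$ by Lemma~\ref{lem:surface}. Thus $\cL^{\vee\vee}$ is also positive. Put $\cG=j_*j^*\cL^{\vee\vee}$.

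Choose an injective $R$-linear map $S\to H^0(\omega)^{\oplus m}$. It induces embeddings $\cL^{\vee\vee}\subseteq\omega^{\oplus m}$ and $\cG\subseteq j_*j^*\omega^{\oplus m}$. The sheaf $\cG_0=\cG\cap\omega^{\oplus m}$ is coherent, and $\cG/\cG_0$ is negative by Lemma~\ref{lem:posneg}\three. Apply Lemma~\ref{lem:posneg}\one\ to $\cG_0/\cL^{\vee\vee}\in\cC(Y)$. This gives $\cL^{\vee\vee}\subseteq\cS\subseteq\cG_0$ with $\cS/\cL^{\vee\vee}$ positive and $\cG_0/\cS$ negative. As $j_*j^*\cS=\cG$, part \one\ follows.

The subsheaf $\cS^{\vee\vee}/\cS$ of $\cG/\cS$ is negative and has dimension at most one, so it vanishes and $\cS$ is reflexive. By \one, every positive subsheaf of $\cG$ lies in $\cS$. Hence every endomorphism of $\cG$ preserves $\cS$, giving \two.
\end{proof}

\subsection{Cohomology and local freeness}
The next result is the reason for normalising $\nu$ so that both statements of Lemma~\ref{lem:posneg}\three\ hold.

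\begin{proposition}
\label{prop:CM}
We have $\RG(Y,\cS)=S$, and $\cS$ is a maximal Cohen--Macaulay sheaf. In particular, $\cS$ is locally free on $Y^\circ$.
\end{proposition}
\begin{proof}
For a coherent sheaf $\cE$ on $Y$, Grothendieck duality gives
\begin{equation}
\label{eqn:duality}
\RHom_Y(\cE,\omega)\cong\RHom_R\big(\RG(\cE),\omega_X\big).
\end{equation}
Let $x\in X$ be a closed point with fibre $Z$, and let $I_x$ be the injective hull of its residue field. Taking first local cohomology at $x$ in \eqref{eqn:duality} yields
\begin{equation}
\label{eqn:H2}
\Hom_Y\big(\cE,\cH^1_Z(\omega)\big)\cong\Hom_R\big(H^2(\cE),I_x\big).
\end{equation}
Thus $H^2(\cE)=0$ if the left-hand side vanishes for all $x$. In particular, $H^2(\cS)=0$ as $\cS$ is positive. We have $H^0(\cS)=S$ as $S$ is reflexive, and $H^1(\cS)$ has finite length by Lemma~\ref{lem:surface}. The triangle $S\to\RG(\cS)\to H^1(\cS)[-1]$ gives an exact sequence
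\[
H^1_Z(\cS)\longrightarrow H^1(\cS)_x\longrightarrow H^2_x(S)=0.
\]
Its first term is $\Hom(\cO_Y,\cH^1_Z(\cS))$, which vanishes because $\cH^1_Z(\cS)$ is negative by \eqref{eqn:localcoh}. Therefore $\RG(\cS)=S$.

Now put $\cS'=\sHom(\cS,\omega)$, and let $W\subseteq Y^\circ$ be the large open set on which $\cS$ is locally free. On $W$, a map $\cS'\to\cH^1_Z(\omega)$ is the same as a map $\cO_W\to\cH^1_Z(\cS)$, so it is zero. Any map $\cS'\to\cH^1_Z(\omega)$ on $Y$ thus has image of finite length, and it vanishes because the target is negative. Hence $H^2(\cS')=0$ by \eqref{eqn:H2}.

Equation \eqref{eqn:duality} gives $\Ext^1_Y(\cS,\omega)=\Ext^1_R(S,\omega_X)=0$. The outer terms of the exact sequence
\[
\Ext^1_Y(\cS,\omega)\longrightarrow H^0\big(\sExt^1(\cS,\omega)\big)\longrightarrow H^2(\cS')
\]
therefore vanish. As $\cS$ is reflexive, $\sExt^1(\cS,\omega)$ has finite length and $\sExt^i(\cS,\omega)=0$ for $i\geq2$. We conclude that $\sExt^i(\cS,\omega)=0$ for all $i>0$, as required.
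\end{proof}

\begin{lemma}
\label{lem:depth}
\begin{enumerate}
\item[\one] The complex $A=\RHom_{Y^\circ}(\cS,\cS)$ satisfies $H^i_\pp(A_\pp)=0$ for $i\leq1$ and for every prime $\pp\subset R$ of height at least two.
\item[\two] Every homomorphism $\cS\otimes\omega\to\cS$ defined on $X^\circ$ extends to $Y^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\pp$ of height at least two and $a\in\{0,1\}$, there are no nonzero maps
\begin{equation}
\label{eqn:nomaps}
\cS\otimes\omega^a\longrightarrow\cH^1_{Z_\pp}(\cS)
\end{equation}
on $Y^\circ\times_X\Spec R_\pp$. In height two this is Lemma~\ref{lem:surface}. In height three, the target may be regarded as a sheaf on $Y^\circ$, where it is negative, while the source is positive by Lemma~\ref{lem:posneg}\two. Since $\cS$ is locally free on $Y^\circ$, the local cohomology of $A_\pp$ vanishes in degrees at most zero, and in degree one it is the space of maps \eqref{eqn:nomaps} for $a=0$. This proves \one.

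For \two, the case $a=1$ in height two shows that the homomorphism has no pole along an exceptional divisor lying over a curve. It is therefore regular on $U\cap Y^\circ$, and it defines a map $\cS\otimes\omega\to j_*j^*\cS/\cS$ on $Y^\circ$. This goes from a positive sheaf to a negative one, so it is zero.
\end{proof}

\section{A fully faithful functor}
\label{sec:functor}
From now on, a \emph{module} is a $G$-equivariant $S$-module, or equivalently, a module over the skew group algebra $\Lambda=S\rtimes G$. The vector bundle $T:=\cS^\vee|_{Y^\circ}$ carries the dual actions of $S$ and $G$. Its fibre over a free orbit is the structure sheaf of that orbit, so $T$ is a flat family of $G$-constellations.

\subsection{An adjoint pair}
For modules $M$ and $N$, let
\[
\Kos(M,N):=\big(M\otimes_\CC\textstyle\bigwedge^\bullet V^*\otimes_\CC N\big)^G
\]
be the invariant part of the Koszul complex of the operators $x\otimes1-1\otimes x$ for $x\in V^*$. It lies in degrees $-3,\dots,0$ and computes $(M\otimes^{\mathbf L}_SN)^G$. We use the same notation for sheaves of modules and for complexes. The actions of $R$ through $M$ and through $N$ agree on the cohomology of $\Kos(M,N)$. Define
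\[
\Psi(N):=\Kos(\cS,N),\qquad\Psi^\circ(N):=\Psi(N)|_{Y^\circ},\qquad\Phi(F):=\RHom_{Y^\circ}(\cS,F).
\]
By tensor-hom adjunction, $\Psi^\circ\colon D^b(\operatorname{Mod}\Lambda)\to D^b(\operatorname{Qcoh}Y^\circ)$ is left adjoint to $\Phi$. We allow infinitely generated modules because $Y^\circ$ need not be proper over $X$. Proposition~\ref{prop:CM} gives
\begin{equation}
\label{eqn:invariants}
\RG\big(Y,\Psi(N)\big)\cong\Kos(S,N)\cong N^G.
\end{equation}

\subsection{The kernel of the composition}
The functor $\Psi^\circ\Phi$ is the integral functor with kernel
\[
\cK:=\big((\cS\boxtimes\cS^\vee)\otimes\textstyle\bigwedge^\bullet V^*\big)^G\quad\text{on }Y^\circ\times Y^\circ.
\]
Each term of $\cK$ is a summand of a finite direct sum of copies of $\cP:=\cS\boxtimes\cS^\vee$, and the cohomology of $\cK$ is supported on $Y^\circ\times_XY^\circ$. Evaluation defines a map $e\colon\cK\to\cO_\Delta$ to the structure sheaf of the diagonal.

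\begin{theorem}
\label{thm:ff}
The map $e$ is a quasi-isomorphism. Hence $\Psi^\circ\Phi\cong\operatorname{id}$, and $\Phi$ is fully faithful.
\end{theorem}
\begin{proof}
\textsc{Step 1}: \emph{$e$ is a quasi-isomorphism on $X^\circ\times X^\circ$.} The quotient map $\pi\colon V\to X$ is finite and flat over $X^\circ$. There we have $\cS=\pi_*\cO_V$ and $\cS^\vee=\pi_*\omega_\pi$, where $\omega_\pi$ is a line bundle. The Koszul complex resolves the diagonal of $V$, so on $X^\circ\times X^\circ$ the complex $\cK$ is quasi-isomorphic to $\Delta_*(\cS^\vee)^G$. Evaluation at $1\in S$ identifies this sheaf with $\cO_\Delta$.

\smallskip
\textsc{Step 2}: \emph{$e$ has a section.} Duality for the diagonal embedding gives
\[
\Hom(\cO_\Delta,\cK)=H^0\big(Y^\circ,\Delta^*\cK\otimes\omega^{-1}[-3]\big),
\]
compatibly with restriction to open subsets. The complex on the right consists of vector bundles in degrees $0,\dots,3$, and its term in degree zero is a direct summand of $\sHom(\cS\otimes\omega,\cS)$. A map $\cO_\Delta\to\cK$ is thus a section of this summand that is killed by the differential. By Lemma~\ref{lem:depth}\two, the inverse of $e$ from Step~1 extends to a map $s\colon\cO_\Delta\to\cK$. The regular function $e\circ s$ equals $1$ on $X^\circ$, and hence on $Y^\circ$. Therefore
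\[
\cK\cong\cO_\Delta\oplus\cV,
\]
where $\cV$ vanishes on $X^\circ\times Y^\circ$.

\smallskip
\textsc{Step 3}: \emph{a depth estimate.} Regard $C:=\RHom(\cP,\cK)$ as a complex of $R$-modules through the first projection. We claim that
\begin{equation}
\label{eqn:depthC}
H^i_\pp(C_\pp)=0\quad\text{for }i\leq0\text{ and every prime }\pp\text{ of height at least two}.
\end{equation}
Computing with \v{C}ech complexes gives $C\cong\Kos(A_1,A_2)$. Here $A_1$ and $A_2$ are copies of the complex $A$ from Lemma~\ref{lem:depth}, with $\Lambda$ acting through $\cS$ and $\cS^\vee$ respectively. Let $\Gamma_\pp$ be the extended \v{C}ech complex of $R_\pp$ on generators of $\pp$. This is a bounded complex of flat $R$-modules such that $-\otimes_R\Gamma_\pp$ computes the local cohomology of the localisation at $\pp$.

The cohomology of $C\otimes_R\Gamma_\pp=\Kos(A_1\otimes_R\Gamma_\pp,A_2)$ is $\pp$-local and $\pp$-power torsion for the first action of $R$, and so also for the second. Tensoring with $\Gamma_\pp$ over the second action therefore leaves the cohomology unchanged, giving
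\[
H^i_\pp(C_\pp)\cong H^i\Kos\big(A_1\otimes_R\Gamma_\pp,\,A_2\otimes_R\Gamma_\pp\big).
\]
By Lemma~\ref{lem:depth}\one, both arguments on the right have cohomology only in degrees at least two. The Koszul complex has length three, so the right-hand side vanishes for $i<2+2-3$. This proves \eqref{eqn:depthC}.

\smallskip
\textsc{Step 4}: \emph{$\cV=0$.} The complex $C'=\RHom(\cP,\cV)$ is a summand of $C$, and its cohomology is supported on $X\setminus X^\circ$. If $C'\neq0$, let $H^i(C')$ be its lowest nonzero cohomology module, and choose an associated prime $\pp$ of this module. Then $\pp$ has height at least two and $H^i_\pp(C'_\pp)\neq0$, so $i\geq1$ by \eqref{eqn:depthC}. In all cases, $\Hom(\cP[k],\cV)=0$ for $k\geq0$. As $\cK$ is an iterated extension of summands of sums of the objects $\cP[k]$ for $0\leq k\leq3$, we obtain $\Hom(\cK,\cV)=0$. The projection $\cK\to\cV$ is thus zero, so $\cV=0$.
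\end{proof}

\section{The stability parameter}
\label{sec:stability}
We now pull the function $\nu$ back along $\Psi$ and identify the resulting semistable modules.

\subsection{The parameter via Hilbert polynomials}
If $N$ is a finite-dimensional module, then the cohomology sheaves of $\Psi(N)$ lie in $\cC(Y)$. For $n\in\ZZ$, the complex of modules $P_n:=\RG(Y,\cS\otimes H^n)$ has finitely generated cohomology. By homotopy invariance, the equivariant Grothendieck group of $V$ has as a basis the classes $[S\otimes\rho^*]$ for irreducible representations $\rho$. Write
\begin{equation}
\label{eqn:Pn}
[P_n]=\sum_\rho m_{n,\rho}[S\otimes\rho^*].
\end{equation}
Since $\RG(\Psi(N)\otimes H^n)\cong\Kos(P_n,N)$ and $\Kos(S\otimes\rho^*,N)\cong\Hom_G(\rho,N)$, we have
\[
\chi\big(\Psi(N)\otimes H^n\big)=\sum_\rho m_{n,\rho}\dim\Hom_G(\rho,N).
\]
For $t\in\RR$, define an additive function on representations by
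\begin{equation}
\label{eqn:theta}
\theta_t(\rho):=\big(t+\tfrac12\big)m_{1,\rho}-2t\,m_{0,\rho}+\big(t-\tfrac12\big)m_{-1,\rho}.
\end{equation}
Comparing with \eqref{eqn:Hilbert} gives $\theta_t(N)=(\nu_0+tr)(\Psi(N))$. In particular $\theta_\varepsilon=\nu\circ\Psi$. The functor $\Psi$ sends a free orbit to the structure sheaf of a point, so $\theta_t(\CC[G])=0$.

Fix a rational number $t$ so close to $\varepsilon$ that $\theta_t$ and $\theta_\varepsilon$ have the same sign, zero included, on every subrepresentation of $\CC[G]$. This is possible because there are finitely many up to isomorphism, and because $\theta_\varepsilon(N)=0$ forces $\theta_t(N)=0$ for all $t$ by irrationality of $\varepsilon$. Set
\[
\theta:=\theta_t\in\Theta.
\]

\subsection{The semistable modules}
By Lemma~\ref{lem:posneg}\one, the positive and negative sheaves form a torsion pair in $\cC(Y^\circ)$. Tilting \cite{HRS} gives a bounded t-structure on the category of bounded complexes on $Y^\circ$ with cohomology in $\cC(Y^\circ)$. Its heart is
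\[
\cA=\big\{F\mid\cH^{-1}(F)\text{ is negative, }\cH^0(F)\text{ is positive, and }\cH^i(F)=0\text{ otherwise}\big\}.
\]
Every $F\in\cA$ has $\nu(F)\geq0$, with equality if and only if $F$ is a sheaf of finite length.

\begin{lemma}
\label{lem:twoterm}
\begin{enumerate}
\item[\one] Let $C$ be a bounded complex of modules whose cohomology lies in degrees $\geq0$ and is killed by an ideal $I\subset R$ of finite colength. Then $\cH^i(\Psi(C))=0$ for $i<-2$, and $\cH^{-2}(\Psi(C))$ is negative.
\item[\two] If $N$ is a finite-dimensional module, then $\Psi^\circ(N)$ has $\cA$-cohomology only in degrees $-1$ and $0$.
\item[\three] If in addition $\Psi(N)$ has finite support, then it is a sheaf of length $\dim N^G$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \one, let $Z\subset Y$ be the preimage of the zero set of $I$. The complex $\Psi(C)$ is supported on $Z$, so it is unchanged by the derived functor of the subsheaf of sections supported on $Z$. It is filtered with graded pieces $(\cS\otimes\bigwedge^kV^*\otimes C)^G[k]$ for $0\leq k\leq3$. By \eqref{eqn:localcoh}, that functor sends the $k$th piece to a complex with cohomology in degrees $\geq1-k$. Hence $\Psi(C)$ has no cohomology below degree $-2$, and $\cH^{-2}(\Psi(C))$ embeds in the negative sheaf $\cH^1_Z(\cS)\otimes_\CC H^0(C)$.

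For \two, the sheaf $\cH^0(\Psi(N))$ is a quotient of $\cS\otimes_\CC N$, so it is positive. Together with \one, this gives the claim.

For \three, the terms of $\Psi(N)$ are maximal Cohen--Macaulay sheaves on a threefold, placed in degrees $-3,\dots,0$. Its local cohomology at any closed point thus vanishes in negative degrees. As the support is finite, $\Psi(N)$ is a sheaf, and its length is given by \eqref{eqn:invariants}.
\end{proof}

Write $\Psi^{-1}_{\cA}(N)$ and $\Psi^0_{\cA}(N)$ for the two $\cA$-cohomology objects of $\Psi^\circ(N)$. The first functor is left exact, and
\begin{equation}
\label{eqn:thetaA}
\theta_\varepsilon(N)=\nu\big(\Psi^0_{\cA}(N)\big)-\nu\big(\Psi^{-1}_{\cA}(N)\big).
\end{equation}
Let $\cW$ be the category of finite-dimensional modules $N$ such that $\theta_\varepsilon(N)=0$ and $\theta_\varepsilon(N')\geq0$ for every submodule $N'$. A $G$-constellation lies in $\cW$ if and only if it is $\theta$-semistable.

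\begin{proposition}
\label{prop:semistable}
A finite-dimensional module $N$ lies in $\cW$ if and only if $\Psi(N)$ has finite support. In particular, a $G$-constellation $N$ is $\theta$-semistable if and only if $\Psi(N)\cong\cO_y$ for a closed point $y\in Y$.
\end{proposition}
\begin{proof}
Suppose that $\Psi(N)$ has finite support. By Lemma~\ref{lem:twoterm}\three, we have $\theta_\varepsilon(N)=0$ and $\Psi^{-1}_{\cA}(N)=0$. Every submodule $N'$ then has $\Psi^{-1}_{\cA}(N')=0$, so $\theta_\varepsilon(N')\geq0$ by \eqref{eqn:thetaA}.

Conversely, let $N\in\cW$. Choose a submodule $N_0\subseteq N$ that is minimal subject to $\Psi^{-1}_{\cA}(N/N_0)=0$. We claim that $F:=\Psi^0_{\cA}(N_0)$ is zero. Suppose not. The complex $\Phi(F)$ has no cohomology in negative degrees, because $\Hom(\cS,\cH^{-1}(F))=0$. The nonzero map $\Psi^\circ(N_0)\to F$ is therefore adjoint to a nonzero map $N_0\to H^0(\Phi(F))$. Let $N_1$ be its image and $N_2\subsetneq N_0$ its kernel. The cone $C$ of $N_1\to\Phi(F)$ satisfies the hypothesis of Lemma~\ref{lem:twoterm}\one, and Theorem~\ref{thm:ff} gives a triangle
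\[
\Psi^\circ(C)[-1]\longrightarrow\Psi^\circ(N_1)\longrightarrow F.
\]
For any $F'\in\cA$, we have $\Hom(F'[1],F)=0$ and
\[
\Hom\big(F'[1],\Psi^\circ(C)[-1]\big)=\Hom\big(\cH^0(F'),\cH^{-2}(\Psi^\circ(C))\big)=0.
\]
Hence $\Hom(F'[1],\Psi^\circ(N_1))=0$ for all $F'\in\cA$, so $\Psi^{-1}_{\cA}(N_1)=0$. The module $N/N_2$ is an extension of $N/N_0$ by $N_1$, so $\Psi^{-1}_{\cA}(N/N_2)=0$. This contradicts minimality of $N_0$ and proves the claim.

Equation \eqref{eqn:thetaA} now gives $0\leq\theta_\varepsilon(N_0)=-\nu(\Psi^{-1}_{\cA}(N_0))\leq0$. It follows that $\nu(\Psi^0_{\cA}(N/N_0))=\theta_\varepsilon(N/N_0)=0$ as well. Thus $\Psi^{-1}_{\cA}(N_0)$ and $\Psi^0_{\cA}(N/N_0)$ have finite length, so $\Psi^\circ(N)$ has finite support. So does $\Psi(N)$, because $Y\setminus Y^\circ$ is finite. The last statement follows from Lemma~\ref{lem:twoterm}\three.
\end{proof}

\section{The moduli spaces}
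\label{sec:moduli}
It remains to apply Proposition~\ref{prop:semistable} in families.

\subsection{The birational component}
We recall the construction from \cite{King} and \cite[Section~2]{CI}. Let $\cR$ be the affine scheme of module structures on the representation $\CC[G]$, with universal family $\cU$, and put $\cU_\rho=\Hom_G(\rho,\cU)$. For $\eta\in\Theta$, the scheme $\cM_\eta$ is the good quotient of the $\eta$-semistable locus $\cR^\eta$ by $\operatorname{Aut}_G(\CC[G])$. It is projective over the affine scheme $\cM_0$, and the equivariant $\QQ$-line bundle
\[
L(\eta)=\bigotimes_\rho\det(\cU_\rho)^{\eta(\rho)}
\]
descends to its polarisation.

The action of $R$ on the line bundle $\cU^G$ defines a morphism $\cM_0\to X$. If a $G$-constellation maps to a free orbit in $X$, then it is the structure sheaf of that orbit, since its part supported there is a nonzero multiple of $\CC[G]$. The family $v\mapsto\bigoplus_{\gamma\in G}\cO_{\gamma v}$ defines a morphism $V\to\cM_0$ lifting $\pi$. Its image is closed and finite over $X$, and it contains the image of $Y_\eta$. Hence $Y_\eta\to X$ is projective and birational.

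\begin{proof}[Proof of Theorem~\ref{thm:main}\one]
The complex $\Kos(\cS,\cU)$ on $Y\times\cR^\theta$ consists of coherent sheaves that are flat over $\cR^\theta$. By Proposition~\ref{prop:semistable}, its restriction to each closed fibre is quasi-isomorphic to a sheaf of length one. It is therefore quasi-isomorphic to a sheaf that is flat over $\cR^\theta$, see \cite[Lemma~4.3]{Bridgeland}. The support of this sheaf lies in the preimage of the support of $\cU$ in $X\times\cR^\theta$, so it is proper over $\cR^\theta$. The sheaf is thus a line bundle on the graph of a morphism $\tilde g\colon\cR^\theta\to Y$. Its pushforward to $\cR^\theta$ is $\cU^G$ as in \eqref{eqn:invariants}, compatibly with the action of $R$, so $\tilde g$ is a morphism over $X$. The construction is equivariant, so $\tilde g$ descends to $g\colon\cM_\theta\to Y$.

Twisting by $H^n$ and pushing forward to $\cR^\theta$ gives $\Kos(P_n,\cU)\cong\cU^G\otimes\tilde g^*H^n$. For any finitely generated module $P$, the complex $\Kos(P,\cU)$ is perfect because $\Lambda$ has finite global dimension, and its determinant is additive in $P$. By \eqref{eqn:Pn}, we obtain equivariant isomorphisms
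\[
\bigotimes_\rho\det(\cU_\rho)^{m_{n,\rho}}\cong\cU^G\otimes\tilde g^*H^n.
\]
Combine the cases $n=1,0,-1$ with the coefficients from \eqref{eqn:theta}. The factors $\cU^G$ cancel, leaving $L(\theta)=\tilde g^*H$. Pullback along a good quotient is injective from the Picard group to the equivariant Picard group, so $L(\theta)=g^*H$ on $\cM_\theta$.

In particular $g^*H$ is ample, so $g$ contracts no complete curve. The proper birational morphism $g\colon Y_\theta\to Y$ is therefore finite, and it is an isomorphism because $Y$ is normal.
\end{proof}

\subsection{A generic parameter}
Define $\eta_0\in\Theta$ by $\eta_0(N)=|G|\dim N^G-\dim N$. On a nonzero proper subrepresentation $N'$ of $\CC[G]$, this is positive if $(N')^G\neq0$ and negative otherwise. For small rational $\delta>0$, the parameter $\theta':=\theta+\delta\eta_0$ is thus generic. Moreover, a $G$-constellation $N$ is $\theta'$-stable if and only if it is $\theta$-semistable and
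\begin{equation}
\label{eqn:criterion}
\text{every nonzero submodule }N'\subseteq N\text{ with }\theta(N')=0\text{ has }(N')^G\neq0.
\end{equation}
Let $g'\colon\cM_{\theta'}\to\cM_\theta\to Y$ be the composition.

\begin{proof}[Proof of Theorem~\ref{thm:main}\two]
For a closed point $y\in Y^\circ$, consider the fibre $T_y=\Phi(\cO_y)$. Theorem~\ref{thm:ff} gives $\Psi^\circ(T_y)\cong\cO_y$. By Proposition~\ref{prop:semistable}, $T_y$ is $\theta$-semistable and $\Psi(T_y)\cong\cO_y$. Let $N'\subseteq T_y$ be nonzero with $\theta(N')=0$. Then $N'\in\cW$, so $\Psi(N')$ is a sheaf of length $\dim(N')^G$. This sheaf is nonzero, because
\[
\Hom\big(\Psi^\circ(N'),\cO_y\big)=\Hom_\Lambda(N',T_y)\neq0.
\]
Thus $T_y$ satisfies \eqref{eqn:criterion}. The family $T$ therefore defines a morphism $\iota\colon Y^\circ\to\cM_{\theta'}$ with $g'\circ\iota=\operatorname{id}$. As $g'$ is separated, $\iota$ is a closed immersion into $(g')^{-1}(Y^\circ)$.

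To see that it is surjective, let $N$ be $\theta'$-stable with $\Psi(N)\cong\cO_y$ for $y\in Y^\circ$. Adjunction gives a nonzero map $N\to T_y$. Both modules are $\theta$-semistable, so $\theta$ vanishes on the image and on the kernel. The image contains the trivial representation by \eqref{eqn:criterion} for $T_y$. As $\dim N^G=1$, the kernel does not, so it is zero by \eqref{eqn:criterion} for $N$. Hence $N\cong T_y$.

Finally, the Zariski tangent space of $\cM_{\theta'}$ at $\iota(y)$ is
\[
\Ext^1_\Lambda(T_y,T_y)\cong\Ext^1_{Y^\circ}(\cO_y,\cO_y)\cong\CC^3
\]
by Theorem~\ref{thm:ff}. The three-dimensional scheme $(g')^{-1}(Y^\circ)$ is thus smooth. In particular it is reduced, so $\iota$ is an isomorphism onto it.
\end{proof}

\begin{remark}
When $Y$ is smooth, $T$ is the tautological bundle on $Y\cong\cM_{\theta'}$. Theorem~\ref{thm:ff} then says that the Fourier--Mukai transform defined by the universal family embeds $D^b(\operatorname{coh}Y)$ into $D^b(\operatorname{coh}^GV)$.
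\end{remark}

\subsection{Contractions of minimal models}
We finish by letting $H$ approach the boundary of the ample cone.

\begin{proof}[Proof of Corollary~\ref{cor:contractions}]
Let $Y\to Y'$ be a morphism over $X$ from a relative minimal model, and let $H_0$ be the pullback of an ample class on $Y'$. The hyperplanes defined by the subrepresentations of $\CC[G]$ cut $\Theta$ into finitely many relatively open rational polyhedral cones $\sigma$. Semistability is constant on each cone, so we may write $Y_\sigma$ for the birational component. For each $\sigma$ such that $Y_\sigma\cong Y$ over $X$, the assignment $\eta\mapsto L(\eta)$ extends to a linear map $L_\sigma$ from the span of $\sigma$ to $N^1(Y/X)_\QQ$.

By Theorem~\ref{thm:main}\one, the cones $L_\sigma(\overline\sigma)$ cover the ample classes. They are closed and finite in number, so they cover the nef classes too. Hence $H_0=L_\sigma(\eta)$ for some such $\sigma$ and some $\eta\in\overline\sigma$. The inclusion of semistable loci induces a projective birational morphism $Y\cong Y_\sigma\to Y_\eta$ under which the polarisation pulls back to $H_0$. This morphism contracts the same curves as $Y\to Y'$, so $Y'$ is the normalisation of $Y_\eta$. For the last statement, $K_Y$ is $f$-semiample by the basepoint-free theorem, so $Y$ dominates the relative canonical model.
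\end{proof}

\end{document}
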